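\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{invariant}[theorem]{Invariant}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\TT}{\mathcal{T}}

\title{Dynamic Edge Connectivity for Every Constant Cut Size\\ with Polylogarithmic Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many edges have to fail before two vertices are disconnected? In a graph that undergoes edge insertions and deletions, polylogarithmic update time has been known only for deciding whether the answer is zero, one, or larger. Worst-case bounds against an adaptive adversary are recent: Meierhans and Probst Gutenberg obtained them for connectivity, and with Yeh [FOCS'26] for $2$-edge connectivity. For larger cuts, the best bounds are subpolynomial, even with amortization.

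We show that for \textbf{every constant $c$}, minimum cuts of at most $c$ edges, both between queried vertices and globally, can be maintained with \textbf{polylogarithmic worst-case update and query time}. The algorithm is randomized and withstands an adaptive adversary.

The result follows from a deterministic reduction to dynamic spanning forest with overhead $2^{O(c^2)}\log^{c+1} n$ per operation, which uses no expanders. The reduction also gives a \textbf{deterministic} algorithm with amortized update time $2^{O(c^2)}\log^{c+3} n$. To our knowledge, these are the first polylogarithmic bounds even for $3$-edge connectivity.
\end{abstract}

\section{Introduction}

Dynamic connectivity asks whether two vertices of a changing graph are joined by a path. Its natural strengthening asks how robustly they are joined: given a threshold $c$, can they be separated by removing at most $c$ edges? If not, they are called $(c+1)$-edge connected. Both questions go back to the early work on dynamic graphs \cite{Fre85,GI91,EGIN97,HK99}.

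For connectivity and for $c=1$, Holm, de Lichtenberg and Thorup \cite{HLT01} gave deterministic algorithms with polylogarithmic amortized update time. For $c\ge 2$, we know of no earlier polylogarithmic bound, even if amortization and randomization are both allowed. Two lines of work come closest.

\paragraph{The Meierhans--Probst Gutenberg Algorithm.} Kapron, King and Mountjoy \cite{KKM13} maintained connectivity in polylogarithmic worst-case time with a Monte-Carlo algorithm. Meierhans and Probst Gutenberg \cite{MP25} then gave a Las-Vegas algorithm that maintains a maximal spanning forest in polylogarithmic expected worst-case time against an adaptive adversary. They use a hierarchy of shrinking graphs in which a deletion causes at most one deletion per level, and all other changes are insertions that go straight to the top. Meierhans, Probst Gutenberg and Yeh \cite{MPY26} extended this to minimum spanning trees and $2$-edge connectivity, with worst-case time bounds and a high probability of success. These algorithms have two limitations:
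\begin{itemize}
\item \textbf{Cut size:} They detect cuts of at most one edge.
\item \textbf{Expanders:} They compute expander decompositions, for which all known near-linear time algorithms are randomized.
\end{itemize}

\paragraph{The Jin--Sun Algorithm.} Jin and Sun \cite{JS21} dynamized the vertex sparsifiers of Chalermsook et al.\ \cite{CDK21} and answered edge connectivity queries deterministically in $n^{o(1)}$ worst-case time. Jin, Sun and Thorup \cite{JST24} obtained the same bound for the global minimum cut. For that problem, El-Hayek, Henzinger and Li \cite{EHL26} reach much larger cut sizes, again in subpolynomial time. The Jin--Sun algorithm also has two limitations:
\begin{itemize}
\item \textbf{Multiplying recourse:} One change to a level of its hierarchy causes many changes to the next. This forces the number of levels to be small and the update time to be superpolylogarithmic.
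\item \textbf{Range:} Its bound for pair queries requires $c=(\log n)^{o(1)}$.
\end{itemize}

\paragraph{Our Contribution.} We extend the guarantee of \cite{MP25} from connectivity to cuts of any constant size. In the \emph{dynamic $c$-cut problem}, a graph $G$ undergoes edge insertions and deletions. A query names two vertices and asks for a minimum cut between them, or for the report that every such cut has more than $c$ edges. After every operation, the algorithm must also output a global minimum cut, or report that $G$ is $(c+1)$-edge connected. Cuts are output as sets of edges.

\begin{theorem}\label{thm:simple}
For every constant $c$, there is a Las-Vegas algorithm for the dynamic $c$-cut problem with polylogarithmic expected worst-case time per update and query. There is also an algorithm with polylogarithmic worst-case time that succeeds with high probability on polynomially long sequences of operations. Both withstand an adaptive adversary.
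\end{theorem}

The case $c=1$ is the $2$-edge connectivity problem solved in \cite{MPY26}. For every $c\ge2$, the theorem improves the subpolynomial bounds of \cite{JS21,JST24,EHL26}, at the price of randomization. The randomness is confined to a spanning forest algorithm that we use as a black box.

\begin{theorem}\label{thm:reduction}
Suppose that a maximal spanning forest can be maintained, in the sense of Section~\ref{sec:prelim}, in time $\TT$ per update. Then for every $c\ge1$ the dynamic $c$-cut problem can be solved in time
\[
2^{O(c^2)}\cdot\log^{c+1}n\cdot(\TT+\log n)
\]
per update and query. The reduction is deterministic, and it preserves worst-case, expected worst-case and amortized bounds.
\end{theorem}

Since the reduction computes no expander decomposition, it also yields new deterministic algorithms.

\begin{corollary}\label{cor:det}
The dynamic $c$-cut problem can be solved deterministically
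\begin{enumerate}
\item in amortized time $2^{O(c^2)}\log^{c+3}n$ per operation, and
\item in worst-case time $n^{o(1)}$ per operation for all $c=o(\sqrt{\log n})$.
\end{enumerate}
\end{corollary}

We do not obtain an algorithm that is at once deterministic, worst-case and polylogarithmic. This is the goal set out in \cite{MP25}, and it remains open for spanning forests. By Theorem~\ref{thm:reduction}, reaching it for spanning forests would reach it for every constant $c$.

\subsection{Overview}

\paragraph{A Hierarchy of Candidate Edges.} We maintain a small set $T$ of \emph{candidate} edges and contract all other edges. Contraction creates no new cuts, so our only task is to ensure that some optimal cut lies inside $T$. This is the viewpoint of the cut containment sets in \cite{CDK21,JS21}.

We start with all edges as candidates. Each of $O(\log n)$ levels takes a snapshot of the graph and contracts four fifths of the remaining candidates. Later operations may make a contracted edge relevant again. The level then \emph{releases} the edge, which stays a candidate until a higher level is rebuilt. Smaller levels are rebuilt more often.

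\paragraph{One Level.} A level sets aside a few \emph{outer} edges. They are chosen so that every small cut splits each remaining piece very unevenly. The small side of such a split is confined to \emph{local sets}, which are connected sets whose size is bounded by a function of $c$.

We also ensure that it never pays to cut around a local set, because cutting the outer edges attached to it is no more expensive. This argument is valid until something changes at the local set. When that happens, we release the edges of all local sets that contain the place of the change.

\paragraph{Controlling the Recourse of Deletions.} The uneven splits must persist under deletions. If a level certified them in the contracted graph, each edge released below would damage its certificate, and the damage would multiply from level to level. Following \cite{MP25}, we instead represent contracted parts by edge-disjoint paths of the real graph. A release destroys no real path, and a deletion destroys at most one per level.

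\paragraph{Controlling the Recourse of Releases.} For connectivity this would suffice. For cuts there is a second source of growth. An edge released by one level is a change for every higher level, which must release further edges around it. These releases trigger more releases, so their number can grow by a constant factor per level.

Our main observation is that this process can be cut off at depth $c$. A release around an edge $f$ is needed only if $f$ itself belongs to the optimal cut. A needed chain of releases therefore consists of distinct edges of one cut, and has length at most $c$. We give each release a \emph{rank}, its depth in the process, and we stop at rank $c$. With $O(\log n)$ levels, an operation then causes $2^{O(c^2)}\log^c n$ releases.

\paragraph{Replacing Expanders by Trunks.} It remains to maintain pieces that small cuts split unevenly. After discarding a few edges, a graph of bounded degree has a maximal spanning forest in which every tree consists of a \emph{trunk} with small branches, and the trunks contain few edges in total. A cut of at most $c$ edges that avoids a trunk separates at most $c$ branches from it. We keep $c+1$ edge-disjoint systems of trunks, so that every small cut avoids one of them. To repair a trunk after a deletion we need just one replacement edge, which the black box supplies.

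\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs and Cuts.} An edge \emph{leaves} a vertex set if exactly one of its endpoints is in the set. A \emph{coloring} of a graph is a map $\chi$ from its vertices to $\{0,1\}$. Its \emph{cut} $\partial\chi$ is the set of bichromatic edges. For $T\subseteq E(G)$, the vertex sets of the components of $G-T$ are the \emph{bags} of $T$. We write $G\langle T\rangle$ for the multigraph obtained by contracting each bag. The colorings of $G\langle T\rangle$ correspond to the colorings of $G$ with $\partial\chi\subseteq T$, and corresponding colorings have the same cut.

\paragraph{Dynamic Graphs.} The input is a simple graph on a fixed set of $n$ vertices. It starts without edges and never has more than $m$ edges, where $n\le m\le n^2$. An initial graph can be loaded by insertions. Operation $\tau=1,2,\dots$ \emph{names} two distinct vertices. It inserts the edge between them, deletes it, or queries the pair. We write $G_\tau$ for the graph after operation $\tau$. An edge that is deleted and inserted again counts as a new edge. We keep a log of the operations and record when each edge was inserted and deleted.

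\paragraph{Forest Structures.} A \emph{forest structure} explicitly maintains a maximal spanning forest of a dynamic graph and changes it only when it must. An insertion adds the new edge if it joins two trees. The deletion of a forest edge adds a replacement edge if there is one. There are no other changes. In particular, we can prescribe the initial forest by inserting its edges first.

The algorithms of \cite{HLT01} and \cite[Section 3.6]{MP25} behave in this way. So does every dynamic minimum spanning forest algorithm, if insertion times are used as weights. We write $\TT$ for the update time on graphs with $O(m)$ vertices and edges, against an adaptive adversary. A \emph{step} is either one update to a forest structure or $O(\log n)$ time of other, deterministic, computation.

\paragraph{Trees and Forests.} We mirror each forest $\Phi$ in link-cut trees with worst-case $O(\log n)$ time per operation \cite{ST83}. We use the following standard compression, as in \cite{HLT01,MP25}. For a vertex set $Z$, let $\Phi_Z$ consist of $Z$ and all paths of $\Phi$ between vertices of $Z$. Its \emph{nodes} are the vertices of $Z$ and the vertices of degree at least $3$ in $\Phi_Z$. The nodes divide $\Phi_Z$ into at most $2|Z|$ edge-disjoint paths, called \emph{segments}.

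All nodes and segments can be found in $O(|Z|)$ steps. Root each tree that meets $Z$ at a vertex of $Z$ and flag the root. For each vertex of $Z$ in turn, find its lowest flagged ancestor and flag the path to it. These ancestors, together with $Z$, are the nodes. Then use a path update to write the name of each segment on its edges. Afterwards, the segment containing a given edge, if any, can be found in $O(1)$ steps. The annotations can be erased in the same way.

\paragraph{Local Sets.} Let $J$ be a graph of maximum degree $3$ and let $Q\geq 1$ be an integer. A nonempty vertex set is \emph{local} in $J$ if it induces a connected subgraph, has at most $Q$ vertices, and is left by at most $c$ edges of $J$. Let $\Loc_J(v)$ be the union of the local sets that contain $v$.

\begin{lemma}\label{lem:local}
The local sets containing $v$ can be listed in time $(Q+c)^{O(c)}$. Moreover, $|\Loc_J(v)|\le 3c\,4^c(Q+1)^2$.
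\end{lemma}

We use two known facts in the proof.
\begin{itemize}
\item A tree of maximum degree $3$ with at least $3z-2$ vertices can be partitioned into subtrees that each have between $z$ and $3z-2$ vertices \cite[Lemma 1]{Fre85}.
\item For every vertex $v$ and vertex set $S\not\ni v$, there is a family of at most $4^c$ vertex sets, each disjoint from $S$ and left by at most $c$ edges, with the following property. Every connected set that contains $v$, is disjoint from $S$, and is left by at most $c$ edges lies in a member of the family. This is the bound on important cuts \cite{Mar06,CLL09}; see \cite[Section 8.2]{CFK15}.
\end{itemize}

\begin{proof}
Grow a set from $v$. Pick an undecided edge that leaves the current set, and branch: either add its other endpoint, or declare that the edge will leave the final set. A local set is reached after fewer than $Q$ choices of the first kind and at most $c$ of the second. This gives the time bound.

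The size bound is trivial if the component of $v$ has at most $3Q$ vertices. Otherwise, partition a spanning tree of the component into subtrees with between $Q+1$ and $3Q+1$ vertices. Choose disjoint sets $S_1,\dots,S_{Q+1}$ that each contain one vertex of every subtree. A local set containing $v$ misses some $S_i$, so it lies in one of the at most $4^c$ sets given by the second fact for $v$ and $S_i$. Such a set contains no subtree entirely. Hence every subtree that it meets contains one of its at most $c$ leaving edges, and it has at most $c(3Q+1)$ vertices in the component. Summing over all $i$ gives the bound.
\end{proof}

\section{Dynamic Small Cuts via Spanning Forests}\label{sec:main}

This section proves the following form of the reduction.

\begin{theorem}\label{thm:mainTech}
There is a deterministic algorithm for the dynamic $c$-cut problem that uses $O(c\log n)$ forest structures, each on $O(m)$ vertices, and performs at most $2^{O(c^2)}\log^{c+1}n$ steps in every operation. Its preprocessing consists of setting up these structures on graphs without edges.
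\end{theorem}

We first describe the hierarchy, assuming an implementation of a single level. Sections~\ref{sec:unbreakable} and~\ref{sec:linked} develop two tools, and Section~\ref{sec:level} builds a level from them. Sections~\ref{sec:analysis} and~\ref{sec:deamortization} analyze the whole algorithm.

\subsection{The Main Algorithm}\label{sec:algorithm}

One forest structure on $G$ tells us whether the global minimum cut is empty. The remaining work consists of two kinds of tasks.

\begin{definition}[Task]
The \emph{pair task} at time $t$ is to minimize $|\partial\chi|$ over the colorings of $G_t$ that give different colors to the two vertices named by operation $t$. If $G_t$ is connected, the \emph{global task} at time $t$ is to minimize $|\partial\chi|$ over its non-constant colorings. A task is \emph{small} if its optimum is at most $c$.
\end{definition}

Levels communicate through streams of candidate edges. The definition of serving a task is the key to the analysis. It says that the rank of a release is paid for by edges of the optimal cut.

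\begin{definition}[Stream]\label{def:stream}
A \emph{stream} starting at time $\sigma$ consists of a \emph{base} $T\subseteq E(G_\sigma)$ and, for each $\tau>\sigma$, a set $A_\tau$ of \emph{items}. An item $(f,r)\in A_\tau$ consists of an edge $f$ inserted no later than time $\tau$ and a \emph{rank} $r\in\{1,\dots,c\}$. We let $T(t)$ be the set of edges of $G_t$ that belong to $T$ or appear in one of $A_{\sigma+1},\dots,A_t$.

The stream \emph{serves} a task at time $t>\sigma$ if there are an optimal coloring $\chi$ and a set $D$ with $D\subseteq\partial\chi\subseteq D\cup T$, and for each $f\in D$ a time $\tau_f\in(\sigma,t]$ and an item $(f,r_f)\in A_{\tau_f}$, such that
\begin{equation}\label{eq:rank}
r_f\le\bigl|\{g\in D:\tau_g\ge\tau_f\}\bigr|\qquad\text{for all }f\in D.
\end{equation}
\end{definition}

If a stream serves a task at time $t$, then $T(t)$ contains an optimal cut. The \emph{trivial stream} starting at $\sigma$ has base $E(G_\sigma)$, and has one item of rank $1$ for each later insertion. It serves every task: let $D$ consist of the edges of an optimal cut that were inserted after $\sigma$. To \emph{advance} a stream to time $\sigma'\ge\sigma$, we replace its base by $T(\sigma')$ and keep the sets $A_\tau$ with $\tau>\sigma'$.

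\begin{claim}\label{clm:advance}
If a stream serves a task at time $t>\sigma'$, it still does after being advanced to $\sigma'$.
\end{claim}
\begin{proof}
Keep $\chi$, and remove from $D$ the edges $f$ with $\tau_f\le\sigma'$. These edges, and the edges of $\partial\chi\cap T$, were inserted by time $\sigma'$ and are present at time $t$. So they lie in $T(\sigma')$. For the edges that remain in $D$, the right-hand side of \eqref{eq:rank} is unchanged.
\end{proof}

A level shrinks the base of a stream at the cost of additional items. It also lists some cuts explicitly, which is needed only for the global task.

\begin{lemma}[Level]\label{lem:level}
There are integers $\alpha=2^{O(c)}$ and $\mu=2^{O(c^2)}$ and a data structure, called a \emph{level}, with the following properties. It reads a stream $(T,(A_\tau))$ starting at $\sigma$, writes a stream $(T',(A'_\tau))$ starting at $\sigma$, and maintains a list of cuts of non-constant colorings of the current graph.
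\begin{enumerate}
\item $|T'|\le|T|/5$.
\item If $A_\tau$ and $A'_\tau$ have $a_r$ and $a'_r$ items of rank $r$, then $a'_1\le a_1+\mu$, and $a'_{r+1}\le a_{r+1}+\alpha a_r$ for $1\le r<c$.
\item Suppose that the input serves a small task at time $t$. Then the output serves it too, or the task is global and the list at time $t$ contains an optimal cut.
\item Given a forest structure that holds $G_\sigma-T$ throughout, initialization takes $2^{O(c^2)}(|T|+1)$ steps. Processing time $\tau$, including reporting a smallest listed cut, takes $2^{O(c^2)}(|A_\tau|+1)$ steps. The level uses $c+1$ further forest structures on at most $10|T|$ vertices.
\end{enumerate}
\end{lemma}

\paragraph{The Hierarchy.} Let $L=\lceil\log_2m\rceil$. For every $j\in\{0,\dots,L\}$ and every multiple $\sigma\ge0$ of $2^j$, we run a level $I(j,\sigma)$. Its input stream starts at $\sigma$ and is chosen as follows.
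\begin{itemize}
\item \underline{If $j=L$ or $\sigma<2^{j+1}$:} The input is the trivial stream.
\item \underline{Otherwise:} Let $\sigma^+$ be the largest multiple of $2^{j+1}$ that is at most $\sigma-2^{j+1}$. The \emph{parent} of $I(j,\sigma)$ is $I(j+1,\sigma^+)$, and the input is the parent's output advanced to $\sigma$. Note that
\begin{equation}\label{eq:gap}
2\cdot2^j\le\sigma-\sigma^+\le3\cdot2^j .
\end{equation}
\end{itemize}
The level $I(j,\sigma)$ is \emph{active} during operations $\sigma+1,\dots,\sigma+3\cdot2^j$. Section~\ref{sec:deamortization} shows how to have it up to date at the end of operation $\sigma+2^j$ and of every later operation during which it is active.

\paragraph{Answering.} At time $t$, let $K_t$ be the set $T(t)$ of the output stream of $I(0,t-1)$. We solve the pair task in $G_t\langle K_t\rangle$. For the global task, we take the smallest among a minimum cut of $G_t\langle K_t\rangle$ and the cuts listed by $I(0,t-1)$ and its ancestors. In either case, if we find no cut of at most $c$ edges, we report that there is none.

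\subsection{Implementing the Unbreakable Decomposition}\label{sec:unbreakable}

Our first tool takes the place of expander decomposition and pruning. Its guarantee is a form of the unbreakability used in parameterized algorithms \cite{CCH16}.

\begin{lemma}\label{lem:unbreakable}
Let $H$ be an $h$-vertex graph of maximum degree $3$ that undergoes edge deletions. Let $q\ge2$ be an integer and $Q=4cq^6$. With $c+1$ forest structures, we can maintain a set $U\subseteq E(H)$ with the following properties.
\begin{enumerate}
\item Initially $|U|\le3(c+1)h/q$. An edge is removed from $U$ only when it is deleted from $H$.
\item For every coloring of the current graph $H$ with at most $c$ bichromatic edges, each component of $H-U$ has a color that appears on at most $Q$ of its vertices.
\end{enumerate}
Initialization takes $O(cq^3h)$ steps. A deletion takes $q^{O(c)}$ steps and adds $q^{O(c)}$ edges to $U$.
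\end{lemma}

We first describe one \emph{layer}. It stores a set $U^\circ$ of \emph{discarded} edges, a maximal spanning forest $\Phi$ of $H-U^\circ$, and a vertex set $\Theta$, the \emph{trunk}. The edges of $\Phi[\Theta]$ are the \emph{trunk edges}. The components of $\Phi$ after removing the trunk edges are the \emph{branches}. The layer outputs the set of all discarded edges and trunk edges. Let $\kappa=4q^6$.

\begin{invariant}\label{inv:trunk}
The trunk meets every tree of $\Phi$ in a nonempty subtree, and every branch has at most $\kappa$ vertices.
\end{invariant}

\paragraph{Initialization.} We divide the vertices into clusters, one cluster at a time. If an undiscarded edge $wv$ joins a clustered vertex $w$ to an unclustered vertex $v$, we pick such an edge. Otherwise, we pick any unclustered vertex $v$ and start a new tree. The vertex $v$ is the \emph{center} of the next cluster. Let $B_i$ be the ball of radius $i$ around $v$ in the subgraph induced by the unclustered vertices.
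\begin{itemize}
\item \underline{If $|B_{2q^2}|\ge q^3$:} The cluster consists of the first $q^3$ vertices found by breadth-first search from $v$. We call it \emph{open}.
\item \underline{Otherwise:} Some $i$ with $q^2\le i<2q^2$ has $|B_{i+1}\setminus B_i|\le q$. The cluster is $B_i$, and we discard all edges between $B_i$ and $B_{i+1}\setminus B_i$. We call the cluster \emph{closed}.
\end{itemize}
We add the search tree of the cluster to $\Phi$. If the cluster starts a new tree, we add $v$ to $\Theta$. Otherwise we add $wv$ to $\Phi$. If, in the latter case, the cluster is open, we also add to $\Theta$ the path in $\Phi$ from $v$ to the center of the cluster of $w$.

\paragraph{Deletions.} We keep $H-U^\circ$ in a forest structure with initial forest $\Phi$. Suppose that an edge $e\in\Phi$ is deleted, and let $e'$ be its replacement, if there is one. For each endpoint of $e$ and $e'$, we add to $\Theta$ the path from that endpoint to $\Theta$ in the old forest. Other deletions leave $\Phi$ and $\Theta$ unchanged.

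\begin{claim}\label{clm:layer}
A layer satisfies Invariant~\ref{inv:trunk}, and its initial output has at most $3h/q$ edges. A deletion adds at most $4\kappa+1$ edges to the output and removes no edge other than the deleted one.
\end{claim}
\begin{proof}
A new tree is started only when no undiscarded edge leaves the clustered vertices. So $\Phi$ is a maximal spanning forest of $H-U^\circ$. A closed cluster has no undiscarded edge to a later cluster, so $w$ always lies in an open cluster. By induction, the center of every open cluster is in the trunk, and the trunk is connected within each tree.

Every edge that attaches an open cluster is a trunk edge. Hence a branch is either a single closed cluster, or lies within one open cluster and the at most $3q^3$ closed clusters attached to it. So it has at most $q^3+3q^6\le\kappa$ vertices.

An open cluster has $q^3$ vertices and adds at most $2q^2+1\le3q^2$ trunk edges. A closed cluster discards at most $3q$ edges, and if it discards any, it has more than $q^2$ vertices. So each cluster contributes at most $3/q$ edges per vertex to the output.

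Now consider the deletion of $e\in\Phi$. Every branch contains a trunk vertex, so each of the at most four added paths lies in a branch. Once they are added, the trunk is still connected in each old tree and contains the endpoints of $e$ and $e'$. Removing $e$ splits its tree and the trunk of that tree in two, and $e'$, if it exists, rejoins both. Every new branch lies within an old one. The new trunk edges are $e'$ and the edges of the four paths.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unbreakable}]
We stack $c+1$ layers, in the manner of the sparse certificates of \cite{NI92}. Let $H_1=H$. Layer $i$ runs on $H_i$ and outputs $U_i\subseteq E(H_i)$, and we let $H_{i+1}=H_i-U_i$. We set $U=U_1\cup\dots\cup U_{c+1}$.

By Claim~\ref{clm:layer}, a deletion from $H_i$ causes at most $4\kappa+2$ deletions from $H_{i+1}$ and no insertions. So $H-U=H_{c+2}$ only loses edges, and the first property follows. A layer needs $O(q^3)$ steps per cluster and $O(\kappa)$ steps per deletion, which gives the stated bounds.

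For the second property, note that the sets $U_i$ are disjoint. So for some $i$, no edge of $U_i$ is bichromatic. In every tree of layer $i$, the trunk is then monochromatic. A vertex of the other color lies in a branch that contains a bichromatic edge, so the tree has at most $c\kappa=Q$ such vertices. Finally, every component of $H-U$ lies within the vertex set of one tree of layer $i$.
\end{proof}

\subsection{Implementing the Well-Linked Partition}\label{sec:linked}

Our second tool is static. It is a variant of the bounded well-linked decomposition of \cite{CDK21}, restricted to local sets.

Let $H$ be an $h$-vertex graph of maximum degree $3$. Each edge is either \emph{thin}, with weight $1$, or \emph{thick}, with weight $c+1$. Given $U\subseteq E(H)$ and a partition of $V(H)$, an edge is \emph{inner} if it is not in $U$ and has both ends in the same part. All other edges are \emph{outer}. Let $J$ be the graph of inner edges. For $W\subseteq V(H)$, define
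\[
d(W)=\text{weight of the inner edges leaving }W,\qquad
b(W)=\sum_{v\in W}\bigl(\text{weight of the outer edges at }v\bigr).
\]

\begin{lemma}\label{lem:linked}
There is an integer $\gamma=2^{O(c)}$, depending only on $c$, such that the following holds. Given $H$, $U$ and $Q$, we can compute in time $(Q+c)^{O(c)}h$ a partition of $V(H)$ into a possibly empty part $X_0$ and \emph{small} parts of at most $Q$ vertices each, such that
\begin{enumerate}
\item at most $\gamma|U|$ edges are outer, and
\item for every local set $P$ of $J$ with $d(P)\le c$, either $b(P)\le d(P)$, or $P$ lies in a small part $X$ and $b(X\setminus P)\le d(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $X_0=V(H)$. While a local set $P$ violates the second property, remove $P$ from its part and make it a new small part. Such a \emph{split} turns at most $c$ inner edges into outer edges. The number of splits equals the final number of small parts, which we now bound.

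Let $\beta\le2(c+1)|U|$ be the initial value of $b(X_0)$. Splitting $P$ off $X_0$ lowers $b(X_0)$ by $b(P)-d(P)\ge1$, and creates a part whose $b$-value is $b(P)+d(P)\geq 1$. There are thus at most $\beta$ such splits. The $b$-values of the parts that they create sum to at most $(2c+1)\beta$.

We claim that a small part $X$ with $b(X)=k$ is eventually divided into at most $\Psi(k)$ parts, where
\[
\Psi(k)=\begin{cases}2^k&\text{if }k\le2c+1,\\ 2^{2c+1}(k-2c)&\text{if }k\ge2c+1.\end{cases}
\]
A split of $X$ has $d(P)<\min\{b(P),b(X\setminus P)\}$. So the two new parts have $b$-values $k''\le k'\le k-1$ with $k'+k''\le k+2c$. By induction, it suffices to check that $\Psi(k')+\Psi(k'')\le\Psi(k)$.
\begin{itemize}
\item If $k\le2c+1$, the left side is at most $2\cdot2^{k-1}=\Psi(k)$.
\item If $k>2c+1\ge k''$, it is at most $\Psi(k-1)+2^{2c+1}=\Psi(k)$.
\item If $k''>2c+1$, it equals $2^{2c+1}(k'+k''-4c)\le\Psi(k)$.
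\end{itemize}
Since $\Psi(k)\le2^{2c+1}k$ for $k\ge1$, there are at most $2^{2c+1}(2c+1)\beta$ splits. This proves the first property.

To find the splits of $X_0$, keep a queue that initially holds all vertices. When a vertex of $X_0$ is taken from the queue, test all local sets containing it, using Lemma~\ref{lem:local}. After a split, add the ends of the new outer edges to the queue. A subset of $X_0$ can become violating only when an edge incident to it becomes outer, so none is left when the queue is empty. Then process each small part by exhaustive search over its local sets. There are at most $h$ splits in total, which gives the running time.
\end{proof}

\subsection{Implementing a Level}\label{sec:level}

We now prove Lemma~\ref{lem:level}. Fix $q=150(c+1)\gamma$ and $Q=4cq^6$. Both are $2^{O(c)}$. This is not circular, because $\gamma$ does not depend on $Q$. In this subsection, bags are always the bags of the input base $T$ in $G_\sigma$.

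\paragraph{The Skeleton.} Let $\Phi$ be the given maximal spanning forest of $G_\sigma-T$, and let $Z$ be the set of endpoints of $T$. Consider the graph on the nodes of $\Phi_Z$ that has a thin edge for each edge of $T$ and a thick edge for each segment. It has at most $5|T|$ edges. Replace each node by a path of \emph{copies}, one for each incident edge, joined by further thick edges. The result is the \emph{skeleton} $H$. It is simple, has maximum degree $3$, and has at most $10|T|$ vertices. We identify its thin edges with $T$.

The copies of the nodes in a bag form one component of the subgraph of thick edges. For each bag that has nodes, we choose one of these copies as its \emph{representative}. A bag is identified by the root of its tree in $\Phi$. For $W\subseteq V(H)$, let $\widetilde W\subseteq V(G)$ be the union of the bags whose representatives are in $W$. The construction gives:
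\begin{equation}\label{eq:lift}
\parbox{0.87\linewidth}{If no thick edge of $H$ leaves $W$, then $W$ is exactly the set of copies of the nodes in $\widetilde W$, and the edges of $G_\sigma$ that leave $\widetilde W$ are exactly the thin edges that leave $W$.}
\end{equation}

\paragraph{Initialization.} We start the structure of Lemma~\ref{lem:unbreakable} on $H$ and apply Lemma~\ref{lem:linked} to its initial set $U$. From now on, the parts, the words inner and outer, and the functions $b$ and $d$ refer to this initial state. The output base $T'$ is the set of outer thin edges. We write $R=T\setminus T'$ for the set of inner thin edges.

We also store every local set $W$ of the initial graph $H$ that is left by at least one edge and by no thick edge. For each stored set, we list the edges that leave it, and we group the listed cuts by size.

\paragraph{Processing Time $\tau$.} Let $J_\tau$ be the graph of those inner edges that, at time $\tau$, have been neither deleted from $H$ nor added to $U$. We place \emph{marks} on vertices of $H$, each with a rank in $\{0,\dots,c-1\}$, and write items to $A'_\tau$ as follows. Bags without a representative are ignored.
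\begin{enumerate}
\item \underline{Deletion:} Suppose that operation $\tau$ deletes an edge of $T$ or an edge of a segment. Then delete the corresponding edge of $H$, if it is still present, and update $U$. For every edge of $J_{\tau-1}$ that is not in $J_\tau$, mark both ends with rank $0$. If the edge is thin, also write it with rank $1$.
\item \underline{Named vertices:} For both vertices named by operation $\tau$, mark the representative of its bag with rank $0$. Drop all stored sets that contain this representative, together with their listed cuts.
\item \underline{Input items:} Copy every $(f,r)\in A_\tau$ to $A'_\tau$. If $r<c$, mark with rank $r$ the representatives of the bags of both endpoints of $f$. If in addition $f$ lies on a segment, mark both ends of the corresponding thick edge with rank $r$.
\item \underline{Releases:} For every mark of rank $r$ placed at time $\tau$ on a vertex $v$, write the following edges with rank $r+1$. If $v$ is in a small part, write all edges of $R$ in that part. If $v\in X_0$, write all edges of $R$ incident to $\Loc_{J_\tau}(v)$.
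\end{enumerate}
Note that input items never delete edges from $H$, so they never change $U$.

\paragraph{Analysis.} We begin with the bookkeeping.

\begin{claim}
Properties 1, 2 and 4 of Lemma~\ref{lem:level} hold, and every listed set is the cut of a non-constant coloring of the current graph.
\end{claim}
\begin{proof}
There are at most $\gamma\cdot3(c+1)\cdot10|T|/q=|T|/5$ outer edges, which is Property 1.

Segments are edge-disjoint and avoid $T$, so an operation deletes at most one edge of $H$. By Lemma~\ref{lem:unbreakable}, the first two rules place $q^{O(c)}=2^{O(c^2)}$ marks, all of rank $0$, and write $2^{O(c^2)}$ items. Each input item places at most four marks, of its own rank. By Lemma~\ref{lem:local}, each mark releases $2^{O(c)}$ edges. This gives Property 2.

Property 4 follows from Lemmas~\ref{lem:local}, \ref{lem:unbreakable} and~\ref{lem:linked}, since $(Q+c)^{O(c)}=2^{O(c^2)}$. In particular, every vertex lies in $2^{O(c^2)}$ stored sets.

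By \eqref{eq:lift}, the set listed for $W$ consists of the edges of $G_\sigma$ leaving $\widetilde W$, and it is nonempty. It is dropped as soon as an operation names a vertex of $\widetilde W$. Until then, it is the set of edges leaving $\widetilde W$ in the current graph.
\end{proof}

The next claim is the core of the argument.

\begin{claim}\label{clm:exchange}
Property 3 of Lemma~\ref{lem:level} holds.
\end{claim}
\begin{proof}
Suppose that the input serves a small task at time $t$. If the task is global, assume that the list at time $t$ contains no optimal cut. We show that the output serves the task.

Fix $D$ and the values $\tau_g,r_g$ for $g\in D$ as in Definition~\ref{def:stream}. Among all optimal colorings $\chi$ with $D\subseteq\partial\chi\subseteq D\cup T$, choose one for which the set
\[
M=(\partial\chi\cap R)\setminus D
\]
is smallest. Let $\rho(\tau)=|\{g\in D:\tau_g\ge\tau\}|$. We will prove:
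\begin{equation}\label{eq:goal}
\text{every $f\in M$ is written at some time $\tau\in(\sigma,t]$ with rank at most $\rho(\tau)+1$.}
\end{equation}
This suffices. Let $D'=D\cup M$, and use the items from \eqref{eq:goal} for the edges of $M$. Then $D'\subseteq\partial\chi\subseteq D'\cup T'$. The items for $D$ were copied to the output and still satisfy \eqref{eq:rank}. An edge $f\in M$ satisfies \eqref{eq:rank} because the right-hand side counts $\rho(\tau_f)$ edges of $D$ as well as $f$ itself.

So fix $f\in M$. Call a mark \emph{good} if it was placed at a time $\tau\in(\sigma,t]$ and has rank at most $\rho(\tau)$. Every mark of rank $0$ placed by time $t$ is good. Since $f\notin D$, we have $|D|\le c-1$, so $r_g\le c-1$ for all $g\in D$. Hence every item $(g,r_g)\in A_{\tau_g}$ does place its marks, and they are good by \eqref{eq:rank}. If a good mark releases $f$, then $f$ satisfies \eqref{eq:goal}. If $f\notin J_t$, then the first rule has written $f$ with rank $1$, and again we are done. Assume from now on that $f\in J_t$.

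\medskip\noindent\emph{Finding a local set.} Give each vertex of $H$ the color of the node that it is a copy of. Consider a bichromatic edge of $H$ that has not been deleted by time $t$. It is either a thin edge in $\partial\chi$, or a thick edge whose segment is intact and contains an edge of $\partial\chi$. Segments are edge-disjoint and avoid $T$, so there are at most $c$ such edges.

By Lemma~\ref{lem:unbreakable}, the component of the current graph $H-U$ that contains $f$ has a color that appears at most $Q$ times. One end of $f$ has this color. Let $P$ be the maximal monochromatic connected set of $J_t$ that contains this end. Since $J_t$ is a subgraph of $H-U$, we have $|P|\le Q$. All edges of $J_t$ that leave $P$ are bichromatic, and $f$ is one of them. So $P$ is local in $J_t$.

Let $X$ be the part that contains $P$. Put $Y=P$ if $X=X_0$, and $Y=X$ otherwise.

\medskip\noindent\emph{Case 1: some vertex of $Y$ has received a good mark.} If $X$ is a small part, this mark releases $f$. So let $X=X_0$.

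Suppose that some edge incident to $P$ was removed from $J$ during $(\sigma,t]$, and let $\tau$ be the last time that this happened. At time $\tau$, a vertex of $P$ received a mark of rank $0$. The edges incident to $P$ are the same in $J_\tau$ and $J_t$, so $P$ is local in $J_\tau$, and this mark releases $f$.

If no such edge was removed, then $P$ is local in $J_\tau$ for all $\tau\in(\sigma,t]$. The good mark in $P$ then releases $f$.

\medskip\noindent\emph{Case 2: no vertex of $Y$ has received a good mark.} We derive a contradiction. By the first rule, no edge incident to $Y$ has been removed from $J$. So $P$ is local in $J_\sigma$, and all inner edges that leave it are undeleted and bichromatic.

None of these edges is thick. Otherwise, its segment would contain an edge of $\partial\chi\setminus T\subseteq D$, and the third rule would have placed a good mark in $P$. Thus $d(P)\le c$, and exactly $d(P)$ inner edges leave $P$.

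By Lemma~\ref{lem:linked}, there is a set $W\in\{P,X\setminus P\}$ with $W\subseteq Y$ and $b(W)\le d(P)$. The inner edges that leave $W$ are those that leave $P$. The outer edges at $W$ are thin, because $b(W)\le c$. So no thick edge leaves $W$, and \eqref{eq:lift} applies. The representatives in $W$ have received no good mark, which has three consequences.
\begin{enumerate}
\item[(a)] No operation in $(\sigma,t]$ named a vertex of $\widetilde W$. So the edges incident to $\widetilde W$ are the same in $G_\sigma$ and $G_t$.
\item[(b)] No edge of $D$ has an endpoint in $\widetilde W$.
\item[(c)] Every bag in $\widetilde W$ is monochromatic. Indeed, by (a) it is connected in $G_t$ by edges outside $T$. By (b), these edges are also outside $D$, and so they are not in $\partial\chi$.
\end{enumerate}

Define $\chi'$ by giving all of $\widetilde W$ a single color and leaving all other vertices unchanged. If $W=P$, use the color opposite to that of $P$. If $W=X\setminus P$, use the color of $P$. In both cases, the $d(P)$ inner edges that leave $W$, among them $f$, become monochromatic. An edge that becomes bichromatic must leave $\widetilde W$. By (a) and \eqref{eq:lift}, it is an outer thin edge at $W$. There are at most $b(W)\le d(P)$ such edges, and they belong to $T'$. Together with (b), this shows that
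\[
|\partial\chi'|\le|\partial\chi|,\qquad D\subseteq\partial\chi'\subseteq D\cup T,\qquad(\partial\chi'\cap R)\setminus D\subseteq M\setminus\{f\}.
\]
If $\chi'$ is feasible for the task, this contradicts the choice of $\chi$. For the pair task it is feasible, since by (a) the two named vertices keep their colors.

It remains to treat the global task when $\chi'$ is constant. Then one color class $S$ of $\chi$ lies inside $\widetilde W$, and by (c) it is a union of bags. Let $W_S\subseteq W$ be the set of copies of its nodes, and let $W'$ be the vertex set of a component of $H[W_S]$, taken in the initial graph $H$. Then $|W'|\le|Y|\le Q$. Every edge of $H$ that leaves $W'$ is thin and belongs to $\partial\chi$. There is at least one such edge, by (a), \eqref{eq:lift} and the connectivity of $G_t$. So $W'$ was stored at initialization, and by (a) it has not been dropped. Its listed cut has at most $|\partial\chi|$ edges and is therefore optimal, contrary to our assumption.
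\end{proof}

This completes the proof of Lemma~\ref{lem:level}.

\subsection{Analyzing the Main Algorithm}\label{sec:analysis}

We first bound the recourse across the hierarchy. Define
\[
\Delta=c\,\mu\,\alpha^{c-1}(L+2)^c=2^{O(c^2)}\log^cn .
\]

\begin{claim}\label{clm:size}
Every stream in the hierarchy has at most $\Delta$ items per time step. The input base of $I(j,\sigma)$ has at most $5\cdot2^j\Delta$ edges, and its output base has at most $2^j\Delta$ edges.
\end{claim}
\begin{proof}
We show that a stream that has passed through $k$ levels has at most $\mu\alpha^{r-1}(k+1)^r$ items of rank $r$ per time step. This holds for the trivial stream, where $k=0$. It is preserved by Property 2 of Lemma~\ref{lem:level}, since $\mu(k+1)+\mu=\mu(k+2)$ and
\[
\mu\alpha^r(k+1)^{r+1}+\alpha\cdot\mu\alpha^{r-1}(k+1)^r\le\mu\alpha^r(k+2)^{r+1}.
\]
As $k\le L+1$ and $r\le c$, the first statement follows.

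For the bases, use downward induction on $j$. A trivial input has a base of at most $m\le2^L$ edges if $j=L$, and of at most $\sigma<2^{j+1}$ edges otherwise. Any other input base consists of edges from the parent's output base and, by \eqref{eq:gap}, from the items of at most $3\cdot2^j$ time steps. So it has at most $2^{j+1}\Delta+3\cdot2^j\Delta$ edges. Property 1 of Lemma~\ref{lem:level} gives the bound on the output base.
\end{proof}

\begin{lemma}\label{lem:correct}
All answers of the algorithm are correct.
\end{lemma}
\begin{proof}
Every cut of $G_t\langle K_t\rangle$ and every listed cut is a cut of $G_t$. So the algorithm never reports a value below the optimum.

Now consider a small task at time $t$. Follow the ancestors of $I(0,t-1)$, beginning with the one whose input is trivial. That input serves the task. By Lemma~\ref{lem:level} and Claim~\ref{clm:advance}, there are two possibilities. Either the task is global and one of these levels lists an optimal cut, or the output of $I(0,t-1)$ serves the task. In the second case, an optimal coloring has its cut inside $K_t$, so it is a coloring of $G_t\langle K_t\rangle$. In both cases the algorithm finds an optimal cut.
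\end{proof}

\subsection{De-amortization}\label{sec:deamortization}

We build the levels in the background, as in the batch schemes of \cite{NSW17,JS21}. A level only reads the log of operations and the output of its parent, and never modifies the parent. So no structure has to be copied or rolled back.

\paragraph{Reusing the Forest Structures.} For each $j$, at most three levels $I(j,\cdot)$ are active at any time. We keep three \emph{slots} for each $j$, each with $c+2$ forest structures, and assign $I(j,\sigma)$ to slot $\sigma/2^j\bmod3$. The previous user of this slot, $I(j,\sigma_0)$ with $\sigma_0=\sigma-3\cdot2^j$, is no longer active after time $\sigma$. If there is no previous user, the slot holds the empty graph $G_0$. The new level sets itself up as follows.
\begin{enumerate}
\item It computes its input base $T$ from the output of its parent. A trivial base is computed from the log if $\sigma<2^{j+1}$. Otherwise $j=L$, and it is computed from the log and the input base of $I(L,\sigma-2^L)$.
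\item It erases the annotations of the previous user, and deletes all edges from the $c+1$ forest structures used for Lemma~\ref{lem:unbreakable}.
\item The remaining forest structure holds $G_{\sigma_0}-T_0$, where $T_0$ was the previous input base. The level inserts $T_0$, replays the operations in $(\sigma_0,\sigma]$, and deletes $T$. The structure then holds $G_\sigma-T$.
\item It initializes according to Lemma~\ref{lem:level}, and then processes times $\sigma+1,\sigma+2,\dots$ in order.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:mainTech}]
By Claim~\ref{clm:size} and Lemma~\ref{lem:level}, setting up $I(j,\sigma)$ takes $2^{O(c^2)}2^j\Delta$ steps, and processing one time step takes $2^{O(c^2)}\Delta$ steps. In every operation we visit the active levels in order of decreasing $j$ and give each a quota of $2^{O(c^2)}\Delta$ steps. With a large enough quota, $I(j,\sigma)$ has caught up by the end of operation $\sigma+2^j$, and it stays up to date afterwards.

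This requires the parent's output to be available. By \eqref{eq:gap}, the parent is up to date from time $\sigma^++2^{j+1}\le\sigma$ on, and it is active until time $\sigma^++6\cdot2^j\ge\sigma+3\cdot2^j$. In particular, at the end of operation $t$, the level $I(0,t-1)$ and all its ancestors are active and up to date.

Claim~\ref{clm:size} gives $|K_t|\le2\Delta$. One more forest structure holds $G_t-K_t$. We update it in $O(\Delta)$ steps by inserting $K_{t-1}$, applying operation $t$, and deleting $K_t$. Its trees are the vertices of $G_t\langle K_t\rangle$. We build this multigraph in $O(\Delta)$ steps, omitting isolated vertices other than those that contain a named vertex. The pair task takes at most $c+1$ augmenting path searches. For the global task, Gabow's algorithm \cite{Gab95} finds a minimum cut or certifies $(c+1)$-edge connectivity in deterministic time $O(c^2\Delta\log\Delta)$.

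There are at most $3(L+1)$ active levels, so an operation takes $2^{O(c^2)}L\Delta=2^{O(c^2)}\log^{c+1}n$ steps. Correctness is Lemma~\ref{lem:correct}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Theorem~\ref{thm:mainTech} bounds the number of steps in every single operation, so worst-case bounds carry over. Every forest structure starts without edges, so amortized bounds carry over too.

For expected worst-case bounds, we pad each operation with updates to a dummy edge between two spare vertices, so that each forest structure receives the same number $2^{O(c^2)}\Delta$ of updates in every operation. Then the positions of the updates that belong to a given operation are fixed in advance, and the bound follows from linearity of expectation. The updates that we send to a forest structure depend on earlier outputs, which is allowed because it withstands an adaptive adversary.
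\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple} and Corollary~\ref{cor:det}]
We apply Theorem~\ref{thm:reduction} to four known algorithms.
\begin{itemize}
\item By \cite[Theorem 1.1]{MP25}, there is a Las-Vegas forest structure with polylogarithmic expected worst-case update time against an adaptive adversary. This gives the first part of Theorem~\ref{thm:simple}.
\item By \cite[Theorem 1.1]{MPY26}, a minimum spanning forest can be maintained in polylogarithmic worst-case time against an adaptive adversary, with high probability of success at each update. A union bound over polynomially many updates gives the second part.
\item By \cite{HLT01}, there is a deterministic forest structure with amortized update time $O(\log^2n)$. This gives the first part of Corollary~\ref{cor:det}.
\item By \cite{NSW17,CGL20}, a minimum spanning forest can be maintained deterministically in worst-case time $n^{o(1)}$. For $c=o(\sqrt{\log n})$, the overhead $2^{O(c^2)}\log^{c+1}n$ is also $n^{o(1)}$. This gives the second part.\qedhere
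\end{itemize}
\end{proof}

\subsection{A Path towards Further Improvements}

The forest structures are the only place where randomness or amortization can enter our algorithm. A deterministic near-linear time expander decomposition would make the algorithms of \cite{MPY26} deterministic. By Theorem~\ref{thm:reduction}, it would then give deterministic polylogarithmic worst-case time for every constant $c$.

The exponent of the logarithm in our bound grows with $c$, because each of the $c$ releases in a chain may happen at any level. We do not know whether time $f(c)\log^{O(1)}n$, or even $(c\log n)^{O(1)}$, is possible. Our proof also does not extend as it stands to vertex cuts, since a single vertex can meet many edges of the skeleton.

\begin{thebibliography}{EGIN97}

\bibitem[CCH$^+$16]{CCH16}
R.~Chitnis, M.~Cygan, M.~Hajiaghayi, M.~Pilipczuk, and M.~Pilipczuk.
Designing FPT algorithms for cut problems using randomized contractions.
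\emph{SIAM J. Comput.}, 45(4), 2016.

\bibitem[CDK$^+$21]{CDK21}
P.~Chalermsook, S.~Das, Y.~Kook, B.~Laekhanukit, Y.~P. Liu, R.~Peng, M.~Sellke, and D.~Vaz.
Vertex sparsification for edge connectivity.
In \emph{SODA}, 2021. arXiv:2007.07862.

\bibitem[CFK$^+$15]{CFK15}
M.~Cygan, F.~V. Fomin, {\L}.~Kowalik, D.~Lokshtanov, D.~Marx, M.~Pilipczuk, M.~Pilipczuk, and S.~Saurabh.
\emph{Parameterized Algorithms}. Springer, 2015.

\bibitem[CGL$^+$20]{CGL20}
J.~Chuzhoy, Y.~Gao, J.~Li, D.~Nanongkai, R.~Peng, and T.~Saranurak.
A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond.
In \emph{FOCS}, 2020. arXiv:1910.08025.

\bibitem[CLL09]{CLL09}
J.~Chen, Y.~Liu, and S.~Lu.
An improved parameterized algorithm for the minimum node multiway cut problem.
\emph{Algorithmica}, 55(1), 2009.

\bibitem[EGIN97]{EGIN97}
D.~Eppstein, Z.~Galil, G.~F. Italiano, and A.~Nissenzweig.
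Sparsification---a technique for speeding up dynamic graph algorithms.
\emph{J. ACM}, 44(5), 1997.

\bibitem[EHL26]{EHL26}
A.~El-Hayek, M.~Henzinger, and J.~Li.
Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time.
In \emph{SODA}, 2026.

\bibitem[Fre85]{Fre85}
G.~N. Frederickson.
Data structures for on-line updating of minimum spanning trees, with applications.
\emph{SIAM J. Comput.}, 14(4), 1985.

\bibitem[Gab95]{Gab95}
H.~N. Gabow.
A matroid approach to finding edge connectivity and packing arborescences.
\emph{J. Comput. Syst. Sci.}, 50(2), 1995.

\bibitem[GI91]{GI91}
Z.~Galil and G.~F. Italiano.
Fully dynamic algorithms for edge-connectivity problems.
In \emph{STOC}, 1991.

\bibitem[HK99]{HK99}
M.~R. Henzinger and V.~King.
Randomized fully dynamic graph algorithms with polylogarithmic time per operation.
\emph{J. ACM}, 46(4), 1999.

\bibitem[HLT01]{HLT01}
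J.~Holm, K.~de~Lichtenberg, and M.~Thorup.
Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity.
\emph{J. ACM}, 48(4), 2001.

\bibitem[JS21]{JS21}
W.~Jin and X.~Sun.
Fully dynamic $s$-$t$ edge connectivity in subpolynomial time.
In \emph{FOCS}, 2021. arXiv:2004.07650.

\bibitem[JST24]{JST24}
W.~Jin, X.~Sun, and M.~Thorup.
Fully dynamic min-cut of superconstant size in subpolynomial time.
In \emph{SODA}, 2024.

\bibitem[KKM13]{KKM13}
B.~M. Kapron, V.~King, and B.~Mountjoy.
Dynamic graph connectivity in polylogarithmic worst case time.
In \emph{SODA}, 2013.

\bibitem[Mar06]{Mar06}
D.~Marx.
Parameterized graph separation problems.
\emph{Theor. Comput. Sci.}, 351(3), 2006.

\bibitem[MP25]{MP25}
S.~Meierhans and M.~Probst Gutenberg.
Dynamic connectivity with expected polylogarithmic worst-case update time.
arXiv:2510.08297, 2025.

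\bibitem[MPY26]{MPY26}
S.~Meierhans, M.~Probst Gutenberg, and Y.-C. Yeh.
Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time.
In \emph{FOCS}, 2026. arXiv:2610.00491.

\bibitem[NI92]{NI92}
H.~Nagamochi and T.~Ibaraki.
A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph.
\emph{Algorithmica}, 7, 1992.

\bibitem[NSW17]{NSW17}
D.~Nanongkai, T.~Saranurak, and C.~Wulff-Nilsen.
Dynamic minimum spanning forest with subpolynomial worst-case update time.
In \emph{FOCS}, 2017. arXiv:1708.03962.

\bibitem[ST83]{ST83}
D.~D. Sleator and R.~E. Tarjan.
A data structure for dynamic trees.
\emph{J. Comput. Syst. Sci.}, 26(3), 1983.

\end{thebibliography}

\end{document}
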